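\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}
\newtheorem*{problem*}{Problem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newenvironment{claimproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\hd}{h_{\mathrm{dim}}}

\title{Conjugacy of transitive SFTs minus eventually periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Salo showed that removing the periodic points does not change the conjugacy classification of transitive subshifts of finite type (SFTs), and asked whether entropy classifies mixing SFTs once the eventually periodic points are removed. We prove that it does, provided that we remove every point with at least one eventually periodic tail. No smaller reading of the term works: removing a countable set preserves the shift equivalence class, and removing a set of less than full dimensional entropy preserves the left ideal class. The last result disproves Bowen's entropy-conjugacy conjecture from 1973.
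\end{abstract}

\section{Introduction}

Mixing SFTs with the same entropy need not be topologically conjugate, but they come close in several senses. By a theorem of Adler and Marcus \cite{AdMa79}, they are conjugate on their doubly transitive points (see \cite{BoBuGo06} for countable alphabets). They are also Borel isomorphic off their periodic points \cite{Ho13,BoBuGo14,Ho19}. This raises the question of how little one can discard and still have a \emph{continuous} isomorphism.

The first proposal is due to Bowen \cite{Bo73}. He defined the dimensional entropy $\hd$ of a non-compact set, and called two systems \emph{entropy-conjugate} if they become topologically conjugate after a set of less than full dimensional entropy is removed from each.

\begin{conjecture*}[Bowen]
Mixing SFTs with the same entropy are entropy-conjugate.
\end{conjecture*}

Boyle, Buzzi and McGoff \cite{BoBuMc15} proved this for SFTs that also have the same left ideal class. To our knowledge the general case has remained open.

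Hochman \cite[Problem~1.9]{Ho13} asked whether it is even enough to discard the periodic points. Salo \cite{Sa23} showed that it is not: a conjugacy between the aperiodic parts of two infinite transitive SFTs always extends to the SFTs themselves. He observed that this extension property fails when more points are removed, and asked the following \cite[Question~1]{Sa23}.

\begin{problem*}[Salo]
Does entropy classify mixing SFTs up to topological conjugacy when their eventually periodic points are deleted?
\end{problem*}

For two-sided sequences, Salo lists several readings of ``eventually periodic''. The condition may be imposed on the right tail, on the left tail, on at least one of them or on both, or one may ask that the point differ from a periodic one in finitely many places. We settle the problem under each reading. Write $X''$ for the set of points of $X$ in which neither tail is eventually periodic.

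\begin{theorem}
\label{thm:Main}
Let $X, Y$ be infinite transitive SFTs. Then $X''$ and $Y''$ are topologically conjugate if and only if $X$ and $Y$ have the same entropy and period.
\end{theorem}

The set $X''$ is much larger than the set of doubly transitive points. For instance, it contains every subshift of $X$ without periodic points, and it has full measure for every nonatomic invariant measure.

Under all the other readings the answer is negative. This follows from two rigidity theorems, which extend Salo's negative answer to Hochman's question from the periodic points to arbitrary small sets.

\begin{theorem}
\label{thm:Bowen}
Two infinite mixing SFTs are entropy-conjugate if and only if they have the same entropy and the same left ideal class. In particular, Bowen's conjecture is false.
\end{theorem}

\begin{theorem}
\label{thm:Countable}
If two infinite mixing SFTs become topologically conjugate after a countable invariant set is removed from each, then they are shift equivalent.
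\end{theorem}

The ``if'' part of Theorem~\ref{thm:Bowen} is \cite[Theorem~1]{BoBuMc15}; our contribution is the converse.

We prove Theorem~\ref{thm:Main} in Section~\ref{sec:Tails}. The proof starts from the Adler--Marcus theorem and uses markers in the tradition of \cite{BoLiRu88}. The merging operation in Claim~\ref{clm:Schemes} is a finite variant of Lazard elimination, a relative of which drives the Loops Lemma of \cite{BoBuGo06}. Theorems~\ref{thm:Bowen} and~\ref{thm:Countable} are proved in Section~\ref{sec:Small}. There we combine the invariants of Krieger \cite{Kr80} and of Boyle, Marcus and Trow \cite{BoMaTr87} with the known fact that a sparse set of words can be avoided by a subshift \cite{RuUs06,Mi12}. Section~\ref{sec:Examples} contains explicit counterexamples, and Section~\ref{sec:Open} lists what we could not decide.

\section{Definitions}

Our reference for symbolic dynamics is \cite{LiMa95}. Subshifts are two-sided, with shift $\sigma(x)_i = x_{i+1}$, and their subsets carry the subspace topology. A \emph{conjugacy} is a shift-commuting homeomorphism, and $\cong$ means that one exists. We write $|u|$ for the length of a word $u$.

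Every transitive SFT is conjugate to the \emph{edge shift} of a finite strongly connected graph, that is, to its set of bi-infinite paths. A path $p$ starts at the vertex $\iota(p)$ and ends at $\tau(p)$. If a \emph{base vertex} $z$ is given, a \emph{loop} is a nonempty path from $z$ to $z$ with no interior visit to $z$. An \emph{excursion} is a loop, a one-sided infinite path that visits $z$ exactly at its endpoint, or a bi-infinite path that avoids $z$. Infinite excursions are always required to have no eventually periodic tail.

Let $X$ be the edge shift of a primitive matrix $A$ with Perron eigenvalue $\lambda > 1$. Let $l, r$ be positive left and right eigenvectors with $l \cdot r = 1$. The entropy is $h(X) = \log\lambda$, and the unique measure of maximal entropy gives the cylinder of a path $p$ the measure $l_{\iota(p)} \lambda^{-|p|} r_{\tau(p)}$. Put
\[ I_A = \sum_i l_i \, \Z[\lambda, \lambda^{-1}] \subset \mathbb{R}. \]
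The \emph{left ideal class} of $X$ is $I_A$ up to multiplication by nonzero scalars \cite{BoMaTr87}.

The \emph{dimension group} $\Delta_A$ consists of the pairs $(v,n)$, where $v$ is an integer row vector and $n \in \Z$, modulo $(v,n) \sim (vA,n+1)$. It has the positive cone given by $v \geq 0$ and the automorphism $(v,n) \mapsto (v,n-1)$. By Krieger's theorem \cite{Kr80}, \cite[Theorem~7.5.8]{LiMa95}, two edge shifts are \emph{shift equivalent} if and only if these triples are isomorphic.

A set $U$ of words \emph{covers} $S \subset X$ if $x_{[0,\infty)}$ begins with a word of $U$ for every $x \in S$. The \emph{$t$-weight} of $U$ is $\sum_{u \in U} e^{-t|u|}$. For subsets of a subshift, Bowen's \emph{dimensional entropy} $\hd(S)$ is the infimum of the $t > 0$ such that $S$ has covers of arbitrarily small $t$-weight. It is shift-invariant, it depends only on right tails, and on a countable union it is the supremum over the parts. Subshifts $X, Y$ are \emph{entropy-conjugate} if $X_0 \cong Y_0$ for some invariant Borel sets with $\hd(X \setminus X_0) < h(X)$ and $\hd(Y \setminus Y_0) < h(Y)$. Bowen only requires $\sigma(X_0) \subset X_0$. This makes no difference, since we may pass to $\bigcap_{n \geq 0} \sigma^n(X_0)$ and the corresponding subset of $Y_0$.

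\section{Removing both tails}
\label{sec:Tails}

\begin{theorem}
\label{thm:Technical}
Let $X, Y$ be the edge shifts of two primitive graphs with base vertices. Suppose that for every $n$, the graphs have the same number of loops of length $n$. Then $X'' \cong Y''$.
\end{theorem}

Fix a length-preserving bijection $w \mapsto w'$ from the loops of $X$ to those of $Y$. Substituting $w'$ for $w$ is usually discontinuous at points with infinite excursions. Instead we join each long loop $w$ to $w'$ by a \emph{route} $w = w_0, w_1, \ldots, w_T = w'$. The intermediate words are made of short loops, so they already occur in both subshifts, and we can advance every $w_i$ by one step as in Hilbert's hotel. The first and last steps are local recodings. The others only change symbols next to long periodic stretches, which is harmless in $X''$. The main obstacle is that a point may contain incomplete pieces of the words $w_i$. We remove these beforehand, by a second hotel argument.

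\begin{proof}
If there are finitely many loops, the substitution is itself a conjugacy, so suppose there are infinitely many.

\paragraph{Letters and tokens.}
The number of concatenations of loops with total length $n$ grows like $\lambda^n$, where $\log\lambda = h(X) = h(Y)$. Deleting a vertex lowers the spectral radius. So there are $1 < \beta < \lambda$ and $C$ such that the two graphs together have at most $C\beta^n$ paths of length $n$ with no interior visit to the base vertex. Fix $\gamma \in (\beta,\lambda)$ and put $\theta = \log\beta/\log\gamma < 1$.

By primitivity there is a finite set $\Lambda$ of loops of $X$ whose concatenations have all large lengths and grow at a rate above $\gamma$. Pick two further loops $m, m'$, and let $N$ be the largest length in $\Lambda \cup \{m,m'\}$. Loops of length at most $N$ are \emph{short}, and all other excursions are \emph{long}. After a conjugacy, we may assume that each short loop $w$ is written in symbols used nowhere else, and that $w'$ is the same word.

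Distinct occurrences of words $mum'$ with $u \in \Lambda^*$ cannot overlap. There is $\omega$ such that for every $n \geq \omega$ at least $10\gamma^n$ of these words have length $n$. We will select finitely many of them as \emph{letters}. To begin with, take six letters $0, 1, \lb, \rb, \triangleright, \triangleleft$ of length $\omega$, and one \emph{pad} letter of each length in $(\omega,2\omega)$. A \emph{filler} is a word $0^j$, possibly preceded by a pad; there is exactly one filler of each length at least $\omega$. We also adjoin a letter $\sharp$ of length $\omega$, which is a new loop written in new symbols.

Let $\Omega_X$ be the set of concatenations of short loops, copies of $\sharp$ and long excursions of $X$ that have no eventually periodic tail. Then $X''$ is the part of $\Omega_X$ without $\sharp$. Define $\Omega_Y$ likewise, and let $\Omega = \Omega_X \cup \Omega_Y$.

A \emph{token} is a word $\lb u \rb$, where $u$ is a concatenation of letters other than the two brackets. Tokens cannot overlap each other or long excursions. If we replace a long excursion or a concatenation of tokens by another such word, no token is created or destroyed elsewhere.

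A position in a word or sequence is \emph{$d$-deep} if it lies in a stretch of consecutive letters containing at least $d$ zeros and at most $20$ other letters. A step $u \to u'$ between words of equal length is \emph{$d$-deep} if every position where they differ is $d$-deep in both.

\begin{claim}
\label{clm:Deep}
For every $x \in \Omega$ there are $d$ and a neighborhood of $x$ in which the origin is never $d$-deep.
\end{claim}

\begin{claimproof}
If the origin is $d$-deep in $x$ for all $d$, then one tail of $x$ is eventually $000\cdots$, which is excluded. For fixed $d$, being $d$-deep depends on a bounded window.
\end{claimproof}

Call a family of words, each with a marked position, \emph{thin} if every point of $\Omega$ has a neighborhood in which only finitely many members occur with the mark at the origin. The set of members that occur in this way is then a locally constant function on $\Omega$. Finite families are thin, and thinness survives moving the marks by a bounded distance. Claim~\ref{clm:Deep} gives the following criterion.
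\begin{itemize}
\item[$(*)$] A family is thin if, for every $d$, the members whose mark is not $d$-deep form a thin family.
\end{itemize}

\begin{claim}
\label{clm:Carrier}
Let $u, u'$ be concatenations of letters with the same number of zeros and the same subsequence of nonzero letters. If both contain $0^d$, then they are joined by a sequence of distinct such words in which every step is $d$-deep.
\end{claim}

\begin{claimproof}
Exchanging $0^j$, where $j \geq d$, with an adjacent letter is a reversible $d$-deep step. By such steps we carry $0^d$ to the right end and then sweep back, taking along all zeros we meet. This leads from $u$ and from $u'$ to the same word. Now delete repetitions.
\end{claimproof}

\paragraph{Cutting excursions.}
We next cut the excursions into longer and longer parts. The construction is carried out separately in each graph.

\begin{claim}
\label{clm:Schemes}
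There are a set $V$ of vertices other than $z$, a finite set of \emph{entries} (paths from $z$ to $V$), and for each $k \geq 0$ finite sets of \emph{$k$-arcs} (from $V$ to $V$) and \emph{$k$-exits} (from $V$ to $z$), none with an interior visit to $z$, such that the following hold.
\begin{itemize}
\item[(a)] Every excursion has at most one factorization into an entry, zero or more $k$-arcs, and a $k$-exit, the entry or exit being omitted at an infinite end. All excursions except finitely many loops have one. In a given excursion, the factor containing a given position is determined by a finite window around it.
\item[(b)] A tail of an infinite path made of $k$-arcs is eventually periodic if and only if the corresponding sequence of arcs is.
\item[(c)] Every $(k+1)$-arc is a product of at least two $k$-arcs. Every $k$-exit is a $(k+1)$-exit, and every $(k+1)$-exit is a product of zero or more $k$-arcs and a $k$-exit.
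\item[(d)] Every $v \in V$ is the end of an entry $b_v$ and the start of a $0$-exit $c_v$, which we call \emph{standard}.
\end{itemize}
We can prescribe a lower bound for the lengths of all entries and exits. After the standard ones are chosen, we can also prescribe a lower bound $L$ for the lengths of the $0$-arcs.
\end{claim}

\begin{claimproof}
Let $V$ be a minimal set of vertices other than $z$ that meets every cycle avoiding $z$. As arcs, take the nonempty paths from $V$ to $V$ with no interior visit to $V \cup \{z\}$. There are finitely many, and by minimality each $v \in V$ has an arc from $v$ to $v$. Fix a large $n \geq |V|$. An entry is a path from $z$ to its first visit to $V$ followed by $n$ arcs, and exits are defined symmetrically. Cutting at the visits to $V$ gives (a) and (b). For (d), pad shortest paths from $z$ to $v$ and from $v$ to $z$ with arcs from $v$ to $v$.

To \emph{merge} an arc $e$, delete it from the set of arcs. Then add the arc $ee'$ for every old arc $e'$ that can follow $e$ (including $e$ itself, if it can), and add the exit $ec$ for every exit $c$ that can follow $e$. In the old factorization of an excursion, each maximal power of $e$ is finite. The only way to refactor it is to pair its terms from the left and to join a leftover term to the next factor. Thus (a) is preserved. So is (b): in a periodic tail of old arcs, either all terms equal $e$ and all new arcs equal $ee$, or the pairing is periodic.

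Merging in turn all the arcs present at the outset makes every arc a product of at least two old ones. Repeat this until all arcs have length at least $L$ to obtain level $0$, and once more for each further level.
\end{claimproof}

We fix the constants in the following order. First make the entries and exits so long that each entry or $0$-exit $p$ can be given its own letter $p^\circ$ of length $|p| - \omega$. This is possible because $\beta < \gamma$. Next choose a large multiple $s$ of $4$, subject to a condition stated below. Then choose $L > N$ so large that
\[ \delta = s\omega/L < 1 - \theta, \]
cut each $0$-arc into \emph{atoms} with lengths in $[L,2L)$, and give each atom $p$ its own letter $p^\circ$ of length $|p| - 2s\omega$. Again there are enough letters if $L$ is large. The two graphs use different letters.

\paragraph{Lanes.}
The \emph{$0$-pieces} of a $0$-arc are its atoms. By (c), a $(k+1)$-arc consists of at least two $k$-pieces. We group these into consecutive pairs and triples, which are its \emph{$(k+1)$-pieces}. A $k$-piece thus consists of atoms $p_1, \ldots, p_a$ with $2^k \leq a \leq 3^k$. Its \emph{rest layout} is the word $0^{sa} p_1^\circ \cdots p_a^\circ 0^{sa}$, which has the same length as the piece. The two words $0^{sa}$ are its left and right \emph{packets}.

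A \emph{lane} $\ell$ consists of one of the two graphs, a \emph{level} $k \geq 1$ and a time $0 \leq t \leq 3^k$. The lanes of a graph are ordered lexicographically by $(k,t)$. For a $k$-arc $e$ we define the \emph{layout} $[e]_\ell$ as follows. Write down the rest layouts of the $(k-1)$-pieces of $e$. Then move each left packet across $t$ atom letters to the left and each right packet across $t$ atom letters to the right, stopping a packet when it reaches the end of its $k$-piece. At time $3^k$ this gives the rest layouts of the $k$-pieces.

The layout of a $0$-exit $c$ is $c^\circ \rb$. The layout of a $(k+1)$-exit $e_1 \cdots e_j c$, factored as in (c), consists of the rest layouts of the $k$-pieces of $e_1, \ldots, e_j$, followed by the layout of $c$.

The \emph{label} of $\ell$ is $1 0^k 1 0^a 1 0^b 1$, where $t = a2^k + b$ and $0 \leq a, b < 2^k$. Put $D_k = s2^{k-2}$, so that the packets in $[e]_\ell$ have at least $2D_k$ zeros. Our condition on $s$ is that, for every $k \geq 1$, a label of level $k$, ten letters of length below $2\omega$ and a standard entry or exit together fit in the space of $D_k/2$ zeros.

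The \emph{plain token} of $e$ in lane $\ell$ is $[e]_\ell$ with its first and last zeros replaced by $\lb$ and $\rb$, and with the label written over the zeros that follow $\lb$. It has the \emph{open ports} $\iota(e)$ on the left and $\tau(e)$ on the right. Two modifications, separately or together, also give plain tokens.
\begin{itemize}
\item For an entry $b$ ending at $\iota(e)$, we may prefix $\lb b^\circ$ instead of overwriting the first zero by a bracket. The left port is then \emph{closed}.
\item For a $k$-exit $c$ starting at $\tau(e)$, we may append the layout of $c$ instead of overwriting the last zero. The right port is then closed.
\end{itemize}
Each lane has finitely many plain tokens. A plain token determines its lane and the path it spells, hence by (a) and (d) also its arc, entry and exit.

Two adjacent tokens are \emph{linked} if they have the same lane and the ports where they meet are open and equal. This applies to plain tokens, and to the final tokens defined below. A \emph{run} is a maximal sequence of linked plain tokens, and it is \emph{proper} if each of its ends is closed or infinite.

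If the $k$-factorization of an excursion $w$ contains an arc, then for each lane $\ell$ of level $k$ in its graph, $w$ is spelled by a proper run $w^\ell$ occupying the same interval. By (a) and (b), every proper run without eventually periodic tails is $w^\ell$ for exactly one $w$ and $\ell$.

If $\ell'$ is the lane after $\ell$ and both runs exist, then
\begin{equation}
\label{eq:LaneStep}
w^\ell \to w^{\ell'} \mbox{ is $D_k$-deep, where $k$ is the level of $\ell$.}
\end{equation}
Indeed, within a level only the labels change and some packets cross one atom letter each. An atom letter that is not crossed stays in place, and one that is crossed is next to a packet both before and after. At a change of level, only labels and brackets change, and these are written over packets.

\paragraph{Routes.}
We now connect the lanes of $X$ to those of $Y$.

\begin{claim}
\label{clm:Routes}
Each long loop $w$ of $X$ has a route $w = w_0, \ldots, w_T = w'$ of words of length $|w|$ with the following properties. After $w$ come all the runs $w^\ell$ in increasing order, then some \emph{middle tokens} containing neither $1$ nor $\sharp$, then all the runs $(w')^\ell$ in decreasing order, and then $w'$. No word occurs twice in all the routes together. For every $d$, only finitely many steps involving a middle token fail to be $d$-deep. Only finitely many routes lack middle tokens.
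\end{claim}

\begin{claimproof}
For finitely many lengths we use no middle tokens, so let $n = |w|$ be large. The last run $w^\ell$ has a level $k$ that tends to infinity with $n$, because for each $k$ only finitely many loops have no $k$-arc. Replace its labels and inner brackets by zeros. This is a $D_k$-deep step, and it yields one token. By Claim~\ref{clm:Carrier}, further $D_k$-deep steps lead to
\[ \lb 0^j x_1 \cdots x_r \rb, \]
where the $x_i$ are the letters of the entry, the atoms and the $0$-exit of $w$. All these tokens determine $w$. Let $n_t$ be the length of the prefix of $w$ spelled by $x_1 \cdots x_t$. Since $|p^\circ| \leq (1-\delta)|p|$ for every atom $p$, we have
\[ |x_{t+1} \cdots x_r| \leq (1-\delta)(n - n_t) + O(1). \]

Fix $\rho$ larger than the lengths of all entries, $0$-exits and atoms. Select $\lceil \gamma^\rho \rceil$ letters of length $\rho$ as \emph{digits}; these are the last letters we need. Put $a(i) = \lceil (\theta i + \delta n/2)/\rho \rceil$. We assign to each loop $w$ of length $n$ a string $y(w)$ of $a(n)$ digits, so that for $0 \leq i \leq n$ the following holds:
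\begin{quote}
if $w \neq \tilde w$, and either $w, \tilde w$ or $w', \tilde w'$ agree in their last $n - i$ edges, then $y(w)$ and $y(\tilde w)$ differ in their first $a(i)$ digits.
\end{quote}
The strings can be chosen one at a time. For given $w$ and $i$ there are at most $2C\beta^i$ competitors $\tilde w$, while there are at least $\beta^i \gamma^{\delta n/2}$ strings of $a(i)$ digits. So the proportion of forbidden choices is at most $2(n+1)C\gamma^{-\delta n/2} < 1$.

Write the first $a(0)$ digits of $y = y(w)$ after the opening bracket, one per step, adjusting the filler each time. Then go through the tokens
\[ \lb\, y_1 \cdots y_{a(n_t)} \; (\mbox{filler}) \; x_{t+1} \cdots x_r \,\rb, \qquad t = 0, 1, \ldots, r, \]
of length $n$. Since $\theta < 1 - \delta$, the filler always has length at least $\delta n/2 - O(1)$. Each step changes only the filler and at most two letters next to it, so its depth tends to infinity with $n$. By the choice of $y$, each of these tokens determines $w$.

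Doing the same for $w'$, with the same string $y(w)$, leads to the same last token $\lb\, y \; (\mbox{filler}) \,\rb$. All earlier tokens contain letters belonging to their own graph. So we can follow the sequence for $w$, and then the sequence for $w'$ backwards.
\end{claimproof}

\paragraph{Removing improper runs.}
We will shorten an improper run from its open end, storing the removed arcs in a new kind of token. Fix a lane $\ell$ of level $k$. For a path $w = e_1 \cdots e_r$ of $k$-arcs with atoms $p_1, \ldots, p_a$, where $r \geq 1$, put
\[ U_*(w) = 0^{sa} p_1^\circ \cdots p_a^\circ 0^{sa}, \qquad U_0(w) = [e_1]_\ell \, U_*(e_2 \cdots e_r), \]
with $U_*$ of the empty path being empty. Let $a'$ be the number of atoms in $e_2 \cdots e_r$, and let $d(\ell,w) = \max(D_k, sa')$. Set aside $D_k$ zeros at each end of the two words. What remains of each still contains $0^{d(\ell,w)}$. By Claim~\ref{clm:Carrier} we can therefore fix a sequence of distinct words from $U_0(w)$ to $U_*(w)$, with $d(\ell,w)$-deep steps, all beginning and ending with $0^{D_k}$. We call them the \emph{bodies} of $w$. Note that $d(\ell,w)$ is below any given bound for only finitely many pairs $(\ell,w)$.

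Given a body, overwrite its last zero by $\rb$, and overwrite a whole number of its first zeros by
\[ c_v^\circ \,\rb\, \lb\, (\mbox{filler of length below } 2\omega)\,(\mbox{label of } \ell)\, \triangleright, \qquad v = \iota(w). \]
The result is the layout of the standard exit $c_v$ followed by a token, which we call a \emph{collector} holding $w$. A collector determines $\ell$, $w$ and the body. Collectors are never regarded as linked to anything.

Let $R$ be a run of lane $\ell$, finite or left-infinite, that ends in an open port. Let its arcs be $\ldots, e_{r-1}, e_r$. We define a list of \emph{states} of $R$, all occupying the same interval.
\begin{itemize}
\item The first state is $R$.
\item Then, for $j = r-1, r-2, \ldots$ as long as $e_j$ exists, and for each body of $e_{j+1} \cdots e_r$ in order, comes the following state: the tokens of $R$ up to $e_j$, with the standard exit attached to $e_j$, followed by the collector with that body.
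\item If $R$ is finite, with first arc $e_1$, the last state is a \emph{right final token}. It is the word $U_0(e_1 \cdots e_r)$ with its left end decorated as in the first token of $R$, with $\sharp\triangleright$ written after the label, and with its last zero replaced by $\rb$.
\end{itemize}
Each state determines $R$ and its own place in the list. We give it the lane and the ports of $R$.

The mirror image of this construction applies to runs that begin with an open port and whose right end is closed or infinite. It uses standard entries and the letter $\triangleleft$, and it produces \emph{left final tokens}. Which end of a token carries the label is immaterial.

Let $X_2$ be the set of points of $\Omega_X$ in which
\begin{itemize}
\item $\sharp$ occurs only inside final tokens,
\item no final token is linked to a neighbor, and
\item every run is proper.
\end{itemize}
Here the lanes of both graphs are included. Define $Y_2 \subset \Omega_Y$ by the same conditions.

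\begin{claim}
\label{clm:Clean}
We have $X'' \cong X_2$ and $Y'' \cong Y_2$.
\end{claim}

\begin{claimproof}
Let $X_1$ be the set of points of $\Omega_X$ in which $\sharp$ occurs only inside right final tokens, no final token is linked, and no run ends in an open right port. We first show $X'' \cong X_1$.

A \emph{cell} is an occurrence of a state whose plain tokens, if any, form an entire run. Cells are disjoint. A cell is \emph{active} unless it is immediately followed by a plain or final token of its lane whose left port equals the right port of the cell. In $X''$, every cell in its first state is active. In $X_1$ there are no such cells, and every final token is an active cell. Let $\Phi$, defined on $X''$, move every active cell to its next state. Let $\Psi$, defined on $X_1$, move every active cell to its previous state.

Under either map a cell keeps its interval, lane and ports, and it still begins with a plain or final token having the same left port. Hence the activity of a cell does not change. No link arises at the right end of an active cell, by the definition of activity. None arises at its left end either. Indeed, the token there either ends another active cell, a case just treated, or it is untouched. In the latter case it would have been linked before, contrary to the maximality of runs or the definition of $X_1$. Finally, an active cell neither begins with a collector nor ends with a closed port, so no new pair of a run and a collector is formed across its boundary. Thus the cells and the active cells are the same before and after, and $\Phi$ and $\Psi$ undo each other.

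This argument does not use the absence of periodic tails, and both rules take a periodic tail to an eventually periodic one. For in such a tail either the active cells are finite and repeat periodically, or only finitely many symbols change. So $\Phi : X'' \to X_1$ is a bijection with inverse $\Psi$.

For continuity, note that a step replaces the last one, two or three tokens of a cell. So $\Phi$ is given by rules $u \to u'$ between finite words, and $\Psi$ by the reverse rules. A rule applies to an occurrence of its word subject to at most two conditions: the cell is active, and, for a step producing a final token, the preceding token is not linked to $u$.

These conditions are locally constant, because the plain and final tokens of a given lane, marked at either end, form a thin family. Indeed, the plain ones are finite in number. Both ends of a final token lie within a bounded distance of the zeros at an end of the word $U_*$ inside it, so $(*)$ applies.

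It remains to see that the words $u$, and likewise the words $u'$, marked at any position where the rule makes a change, form a thin family. For the rules that pass from one body of $w$ to the next, this follows from $(*)$, since they are $d(\ell,w)$-deep. Every other rule only changes decorations written over packets, so it is $D_k$-deep. By $(*)$ we may therefore fix the lane. Apart from finitely many rules, $u$ then ends in a collector with body $U_*(w)$, and the changes lie within a bounded distance of the zeros at the left end of this body. All but boundedly many of these zeros are present in both $u$ and $u'$, and their number tends to infinity with $|w|$. So $(*)$ applies again, and $\Phi$ and $\Psi$ are continuous.

The mirror image of this argument gives $X_1 \cong X_2$. Every run in $X_1$ has a closed or infinite right end, so the mirrored states are defined. A run with an open left port is active, since final tokens are not linked. The right final tokens are untouched and stay unlinked, and no open right port is exposed. The proof for $Y$ is the same.
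\end{claimproof}

\begin{claim}
\label{clm:Advance}
We have $X_2 \cong Y_2$.
\end{claim}

\begin{claimproof}
The \emph{parcels} of $x \in X_2$ are its long excursions, its runs and its middle tokens. They are disjoint. Since all runs are proper, each finite parcel is a word $w_i$ with $i < T$ on exactly one route, and we replace it by $w_{i+1}$. Infinite parcels move in the same direction. An excursion of $X$ enters the first lane of $X$, and a run in a lane of $X$ passes to the next lane. A run in a lane of $Y$ passes to the previous lane, or from the first lane to its excursion.

No parcel has an open port at either end, so no links are made or broken across its boundary. Hence the parcels of the image are exactly the images of the parcels, and the conditions on final tokens and runs are preserved. Going backwards along the routes undoes the map. A periodic tail in the image would either consist of periodically repeated finite parcels and untouched material, or lie in one infinite parcel. In both cases $x$ would have an eventually periodic tail, in the second case by (b). The same holds for the backward map, so we have a shift-commuting bijection $X_2 \to Y_2$.

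By symmetry it suffices to prove that this map is continuous. Fix $x$, and take $d$ and a neighborhood as in Claim~\ref{clm:Deep}. By \eqref{eq:LaneStep} and Claim~\ref{clm:Routes}, in this neighborhood the symbol at the origin can only be changed by
\begin{itemize}
\item[(i)] a step between an excursion and a first lane, or between consecutive lanes of level at most some $k_0$, or
\item[(ii)] one of finitely many other steps, each between two finite words.
\end{itemize}
Whether a given step of type (ii) applies at the origin is a clopen condition. For type (i), the origin must lie in a long excursion or in one of finitely many plain tokens, and this is also a clopen condition. A finite window of $x$ then determines any given window of the underlying excursion. By (a), it therefore determines the factor containing the origin at the new level, together with the neighboring factors. These determine the new symbol.
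\end{claimproof}

Claims~\ref{clm:Clean} and~\ref{clm:Advance} give $X'' \cong X_2 \cong Y_2 \cong Y''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Suppose first that $X$ and $Y$ are mixing and have equal entropy. By the Adler--Marcus theorem \cite{AdMa79}, there is a mixing SFT $W$ with almost invertible factor maps onto $X$ and $Y$. After recoding, the map onto $X$ is a one-block code between vertex shifts under which some symbol has exactly one preimage symbol \cite[Proposition~9.1.7, Theorems~9.1.11 and~9.2.2]{LiMa95}. Take these two symbols as base vertices.

Every loop of $X$ lifts to a loop of $W$. The lift is unique, because a finite-to-one code cannot identify two distinct paths with the same endpoints \cite[Theorem~8.1.16]{LiMa95}. Conversely, loops of $W$ project to loops. Theorem~\ref{thm:Technical} now gives $W'' \cong X''$, and in the same way $W'' \cong Y''$.

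If $X$ has period $p$, it is a cyclic union of $p$ clopen sets, on each of which $\sigma^p$ is a mixing SFT of entropy $p\,h(X)$. Applying the mixing case to one such set in $X$ and one in $Y$, and extending equivariantly, proves the general case.

Conversely, the measure of maximal entropy of $X$ is carried by $X''$, and likewise for $Y$. So a conjugacy $X'' \to Y''$ forces $h(X) = h(Y)$ and is an isomorphism of these measures. The period is the number of eigenvalues of this measure-preserving system.
\end{proof}

\section{Removing small sets}
\label{sec:Small}

\begin{theorem}
\label{thm:Rigid}
Let $X, Y$ be the infinite edge shifts of primitive matrices $A, B$. Let $\phi : X_0 \to Y_0$ be a conjugacy between invariant Borel sets with $\hd(X \setminus X_0) < h(X)$ and $\hd(Y \setminus Y_0) < h(Y)$. Then $h(X) = h(Y)$, and $I_A = \kappa I_B$ for some $\kappa > 0$. If the two inequalities also hold for dimensional entropy with respect to $\sigma^{-1}$, then $X$ and $Y$ are shift equivalent.
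\end{theorem}

We do not control the coding radius of $\phi$ at typical points. The idea is to work instead near a subshift that avoids the removed sets altogether.

\begin{proof}
Let $\mu, \nu$ be the measures of maximal entropy. A cylinder of length $n$ has $\mu$-measure $O(e^{-h(X)n})$, so $\mu(X_0) = 1$, and similarly $\nu(Y_0) = 1$. Transporting these measures by $\phi$ and $\phi^{-1}$ shows that $h(X) = h(Y) = \log\lambda$, and then $\phi_*\mu = \nu$ by uniqueness.

The \emph{stable set} $W(x)$ is the union of the compact sets $W_n(x) = \{x' \;|\; x'_{[n,\infty)} = x_{[n,\infty)}\}$. By a \emph{compact open} subset of $W(x)$ we mean a clopen subset of some $W_n(x)$. Unstable sets are defined in the same way using left tails.

\begin{claim}
\label{clm:Avoid}
There is a nonempty subshift $K \subset X_0$ such that $W(x) \subset X_0$ and $W(\phi(x)) \subset Y_0$ for all $x \in K$. Under the additional hypothesis, we may require the same of the unstable sets.
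\end{claim}

\begin{claimproof}
Choose $t < \log\lambda$ above the dimensional entropies in the hypothesis. Choose $n$ and a set $Q$ of $q > e^{tn}$ paths of length $n$ from one vertex to itself, and put $c = e^{-tn}$.

We recall the criterion of \cite{Mi12}: if $F$ is a set of nonempty words over $Q$ with $\sum_{f \in F} c^{|f|} \leq qc - 1$, then some point of $Q^\Z$ avoids $F$. To see this, let $g_j$ count the words of length $j$ that avoid $F$, with $g_j = 0$ for $j < 0$. If $g_{i+1} \geq g_i/c$ for all $i < j$, then
\[ g_{j+1} \geq q g_j - \sum_{f \in F} g_{j+1-|f|} \geq g_j \Big( q - \sum_{f \in F} c^{|f|-1} \Big) \geq g_j/c. \]
So all $g_j$ with $j \geq 0$ are positive, and compactness gives the point.

A path $u$ with $|u| \geq 3n$ can be excluded in all $n$ phases by forbidding at most $n$ words over $Q$, each of length at least $|u|/n - 2$. Hence there is $\eta \in (0,1)$ such that every set of words of $t$-weight at most $\eta$ is avoided by some point of $X$.

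Let $U_1$ be a cover of $X \setminus X_0$ of weight at most $\eta/2$, and let $K_1$ be the subshift of $X$ avoiding $U_1$. A point outside $X_0$ has a word of $U_1$ starting at every position, because $X_0$ is invariant. So the stable sets of points of $K_1$ lie in $X_0$. In particular $\phi$ restricts to a conjugacy between the subshifts $K_1$ and $\phi(K_1)$, whose inverse is given by a local rule of some radius $R$.

Now take a cover $U_2$ of $Y \setminus Y_0$ of weight at most $e^{-2Rt}\eta/2$. Apply the local rule to those words of $U_2$ that occur in $\phi(K_1)$. This shortens each by $2R$, so the resulting words have total weight at most $\eta/2$. Forbidding them in $K_1$ leaves a nonempty subshift $K$ such that $\phi(K)$ avoids $U_2$, as required. For unstable sets, include covers with respect to $\sigma^{-1}$ in $U_1$ and $U_2$.
\end{claimproof}

Since $K$ is compact and $\phi$ is continuous at its points, there is $R$ such that
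\begin{equation}
\label{eq:Radius}
x \in K, \quad x' \in X_0, \quad x'_{[-R,R]} = x_{[-R,R]} \implies \phi(x')_0 = \phi(x)_0,
\end{equation}
and such that the same holds for $\phi^{-1}$ and $\phi(K)$. Fix $x \in K$ and let $y = \phi(x)$. Then $\phi$ maps $W_n(x)$ continuously into $W_{n+R}(y)$, and $\phi^{-1}$ maps $W_n(y)$ continuously into $W_{n+R}(x)$. So $\phi$ induces a bijection between the compact open subsets of $W(x)$ and those of $W(y)$.

The formula $m_A(W_n(x')) = l_{\iota(x'_n)}\lambda^n$, for $x' \in W(x)$, defines a finitely additive measure on the compact open subsets of $W(x)$. By primitivity, every vertex occurs as $\iota(x'_n)$ when $n$ is sufficiently negative. Together with $lA = \lambda l$, this shows that the values of $m_A$ generate the group $I_A$. Define $m_B$ on $W(y)$ in the same way. The following claim then gives $I_A = \kappa I_B$.

\begin{claim}
\label{clm:Ratio}
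The ratio $m_A(S)/m_B(\phi(S))$ is the same for all nonempty compact open $S \subset W(x)$.
\end{claim}

\begin{claimproof}
Let $T = \phi(S)$. Write $S^n$ for the set of points that agree with some point of $S$ on $(-\infty,n)$, and define $T^n$ similarly. For large $n$ these sets are clopen, and
\begin{equation}
\label{eq:Thick}
\mu(S^n) = m_A(S)\lambda^{-n} r_{\iota(x_n)}, \qquad \nu(T^n) = m_B(T)\lambda^{-n} r'_{\iota(y_n)},
\end{equation}
where $r'$ is the right eigenvector of $B$.

For large $n$ we have $\phi(S^n \cap X_0) \subset T^{n-R}$. Indeed, for a suitable large $M$, membership in $T^{n-R}$ means a condition on the coordinates in $[-M,M)$ together with agreement with $y$ on $[M,n-R)$. The first holds by continuity of $\phi$ at the points of the compact set $S$, and the second by \eqref{eq:Radius}. Symmetrically, $\phi^{-1}(T^{n-R} \cap Y_0) \subset S^{n-2R}$. Let $E_n$ be the set of points of $X_0$ that agree with $x$ on $[n-2R,n)$. Since $S^n \cap X_0 = S^{n-2R} \cap E_n$, we obtain
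\[ \phi(S^n \cap X_0) = T^{n-R} \cap \phi(E_n). \]

Let $n \to \infty$ along a subsequence, independent of $S$, on which $\sigma^n(x)$ converges. Then $\sigma^n(y)$ converges to some $y^*$, and $\sigma^n(E_n)$ is eventually a fixed set $E$, clopen in $X_0$. From $\phi_*\mu = \nu$ we get
\[ \frac{\mu(S^n)}{\nu(T^{n-R})} = \nu\big( \phi(E) \;\big|\; \sigma^n(T^{n-R}) \big). \]
By the Markov property, the conditional measures on the right converge weakly to the measure $\nu^*$ that copies $y^*$ on $(-\infty,-R)$ and continues according to the transition probabilities of $\nu$. This limit does not depend on $S$.

A cylinder on the coordinates $[0,j)$ has $\nu^*$-measure $O(\lambda^{-j})$, so $\nu^*(Y_0) = 1$. Since $\phi(E)$ is clopen in the dense set $Y_0$, there are disjoint open sets $O, O' \subset Y$ that cover $Y_0$ and satisfy $O \cap Y_0 = \phi(E)$. The boundary of $O$ misses $Y_0$, so it is $\nu^*$-null. Hence the displayed ratio tends to $\nu^*(O)$. By \eqref{eq:Thick}, that ratio equals $m_A(S)/m_B(T)$ times a positive factor which is eventually constant and does not depend on $S$.
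\end{claimproof}

Now assume the additional hypothesis. Let $\mathcal{S}$ and $\mathcal{U}$ be the families of compact open subsets of the stable and of the unstable sets of points of $K$. As above, $\phi$ maps them bijectively to the corresponding families for $\phi(K)$.

Following Krieger, we give a set $P \in \mathcal{U}$ a class in $\Delta_A$. For large $n$, the set $P$ is a finite disjoint union of sets obtained by fixing all coordinates in $(-\infty,n)$. Its class is $(v,n)$, where $v_i$ counts those of the fixed pasts that end at the vertex $i$. These classes generate the positive cone, and $\sigma$ acts on them by the automorphism of $\Delta_A$. If $S = W_m(x') \in \mathcal{S}$, then for large $j$
\[ |P \cap \sigma^{-j}(S)| = (vA^{m+j-n})_{\iota(x'_m)}, \]
and every vertex occurs as $\iota(x'_m)$ for some such $S$. Therefore an integer combination $\sum_i a_i P_i$ has class zero if and only if, for every $S \in \mathcal{S}$,
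\[ \sum_i a_i \, |P_i \cap \sigma^{-j}(S)| = 0 \quad \mbox{for all large } j. \]
This condition is preserved by $\phi$ and by $\phi^{-1}$. So $\phi$ induces an isomorphism $\Delta_A \to \Delta_B$ that respects the cones and the automorphisms, and $X$ and $Y$ are shift equivalent.
\end{proof}

Theorem~\ref{thm:Countable} follows, since a countable set has dimensional entropy zero in both time directions. The equivalence in Theorem~\ref{thm:Bowen} follows by combining Theorem~\ref{thm:Rigid} with \cite[Theorem~1]{BoBuMc15}. The failure of Bowen's conjecture is made explicit in Example~\ref{ex:Bowen}.

\section{Counterexamples to stronger statements}
\label{sec:Examples}

Our first example shows that Theorem~\ref{thm:Main} needs both tails.

\begin{example}
\label{ex:Bowen}
Let $X, Y$ be the edge shifts of
\[ A = \begin{pmatrix} 4 & 1 \\ 1 & 0 \end{pmatrix}, \qquad B = \begin{pmatrix} 3 & 2 \\ 2 & 1 \end{pmatrix}. \]
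Both matrices are primitive with Perron eigenvalue $\lambda = 2 + \sqrt5$, and $\Z[\lambda,\lambda^{-1}] = \Z[\sqrt5]$. Their left eigenvectors are proportional to $(\lambda,1)$ and $(\alpha,1)$, where $\alpha = (1+\sqrt5)/2$. So up to scalars, $I_A = \Z[\sqrt5]$ and $I_B = \Z[\alpha]$. The second group is closed under multiplication by $\alpha$ and the first is not, so they are not proportional. Thus $X$ and $Y$ are not entropy-conjugate.

The points with an eventually periodic right tail have only countably many right tails, so they form a set of dimensional entropy zero. Hence $X$ and $Y$ do not become conjugate when these points, or any invariant Borel subsets of them, are removed. Both matrices are symmetric, so reversing time gives the same conclusion for left tails. This covers every reading in \cite{Sa23} except that of Theorem~\ref{thm:Main}.
\end{example}

The next pair is the special case of Hochman's question singled out in \cite{Sa23}.

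\begin{example}
\label{ex:Colorings}
Let $X$ be the full shift on two symbols, and let $Y$ be the SFT of proper $3$-colorings of $\Z$. Both are mixing with entropy $\log 2$, so $X'' \cong Y''$. Shift equivalent SFTs have the same number of fixed points, whereas $X$ has two and $Y$ has none. So by Theorem~\ref{thm:Countable}, no removal of countable invariant sets makes $X$ and $Y$ conjugate.
\end{example}

\section{Open problems}
\label{sec:Open}

For the smaller sets of eventually periodic points, we have shown that entropy is not a complete invariant, but we have not found the full classification.

\begin{question}
Do shift equivalent mixing SFTs become conjugate when the points with two eventually periodic tails are removed?
\end{question}

By Theorem~\ref{thm:Countable}, a positive answer would characterize shift equivalence as conjugacy off a countable set.

\begin{question}
Do mixing SFTs with the same entropy and left ideal class become conjugate when the points with an eventually periodic right tail are removed?
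\end{question}

The construction of Section~\ref{sec:Tails} does not apply to either question, because it makes long-range changes at both ends of a long stretch of zeros. Our results also leave open the question in \cite{Sa23} about embeddings and factor maps between the aperiodic parts of the two subshifts in Example~\ref{ex:Colorings}.

\end{document}
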